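\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Bbf}{\mathbb{B}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\bsh}{\backslash}

\begin{document}

\title{On families of smooth curves over compact ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that a compact ball quotient surface can carry a family of smooth curves of maximal variation. For every $g\geq 8$ we find a torsion-free cocompact arithmetic lattice $\Gamma\subset\PU(2,1)$ and a family of smooth curves of genus $g$ over $\Gamma\bsh\Bbf^2$ whose classifying map is generically finite. The monodromy of this family does not virtually factor through any subgroup of a finite product of free groups and surface groups. By the same method, every Atiyah--Kodaira surface of double covering type has arbitrarily small deformations which are holomorphic images of compact ball quotients.
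\end{abstract}

\maketitle

\section{Introduction}

This paper concerns holomorphic maps from compact locally symmetric varieties to the moduli space of smooth curves, and we construct such maps of rank two on ball quotients. In this section we state the problem, survey what was known, and describe the construction.

\subsection{Locally symmetric families of curves}

Let $\Mcal_g$ be the moduli space of smooth projective complex curves of genus $g\geq2$, and let $\Mod_g$ be the mapping class group. A family of smooth curves over a complex manifold $Z$ has a classifying map $Z\to\Mcal_g$ and a monodromy homomorphism $\pi_1(Z)\to\Mod_g$. It is of \emph{maximal variation} if the classifying map is generically finite onto its image.

Families over locally symmetric varieties were studied by Hain \cite{hain}; see also Farb's problem list \cite[\S2.2]{farb} for the corresponding questions on lattices. By the theorem of Farb and Masur \cite{fm}, a homomorphism from an irreducible lattice of real rank at least two to $\Mod_g$ has finite image. Yeung \cite{yeung} proved the same for lattices in $\mathrm{Sp}(n,1)$, $n\geq 2$, and in $F_4^{-20}$. Thus the only irreducible locally symmetric varieties which can carry a non-isotrivial family of smooth curves are the quotients $\Gamma\bsh\Bbf^n$ of the complex ball.

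For $n=1$, families over a compact base were found by Kodaira \cite{kodaira} and Atiyah \cite{atiyah}. Their total spaces are called Kodaira surfaces. This leaves the following problem.

\begin{question}\label{question}
Is there a family of smooth curves of maximal variation over a compact ball quotient of dimension at least two?
\end{question}

As far as we know, this question was open. Some compact ball quotients map onto curves of genus at least two, by the work of Livn\'e \cite{livne} and Deraux \cite{deraux}, and one can pull back families from these curves, but such families have only one modulus. The ball quotients of Deligne and Mostow \cite{dm} parametrize cyclic coverings of $\Pbb^1$, but these coverings degenerate along the mirrors. A Kodaira surface carries a family of maximal variation after a finite \'etale base change, but it is never a ball quotient, by Liu \cite{liu}; see also Koziarz and Mok \cite{km}.

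A related question of Gromov asks whether every smooth projective variety has a deformation which is dominated by a compact ball quotient. The work closest to ours is that of Stover \cite{stover} on this question. He showed that for any $g_1,g_2\geq 0$ some compact ball quotient is birational to a product of curves of genera $g_1$ and $g_2$. We need to dominate a covering of a product branched along curves of negative self-intersection, and not only the product.

\subsection{The main results and the idea of the construction}

Our first result answers Question \ref{question} affirmatively.

\begin{theorem}[Families of maximal variation]\label{main}
For every $g\geq8$ there exist a torsion-free cocompact arithmetic lattice $\Gamma\subset\PU(2,1)$ and a family of smooth curves of genus $g$ over $Z=\Gamma\bsh\Bbf^2$ such that the classifying map $Z\to\Mcal_g$ contracts only finitely many curves. In particular the family is of maximal variation. Moreover, $Z$ maps holomorphically onto a Kodaira surface with fibres of genus $4$.
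\end{theorem}

The monodromy of these families cannot be obtained by combining maps from $Z$ to curves and to tori.

\begin{corollary}[Homomorphisms to mapping class groups]\label{monodromy}
Let $\rho:\Gamma\to\Mod_g$ be the monodromy of a family as in Theorem \ref{main}, and let $\Gamma'\subset\Gamma$ be of finite index. If $\chi_1,\dots,\chi_r$ are homomorphisms from $\Gamma'$ to free groups or to closed surface groups, then $\bigcap_i\ker\chi_i\not\subset\ker\rho$.
\end{corollary}

Let $C$ be a curve of genus $h\geq2$. By an \emph{Atiyah--Kodaira surface} over $C$ we mean a smooth connected surface $S$ with a finite morphism $S\to C\times C$ whose branch locus is the diagonal and whose ramification indices are at most $2$. Atiyah's examples and the double coverings among Kodaira's examples are of this form. Our second result answers Gromov's question for these surfaces. We put $\zeta=e^{2\pi i/3}$.

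\begin{theorem}[Domination of Atiyah--Kodaira surfaces]\label{domination}
Suppose that $C$ has a holomorphic $1$-form with simple zeros whose periods, relative to its zeros, lie in $\Qbb(\zeta)$. Then every Atiyah--Kodaira surface over $C$ is the image of a compact ball quotient surface under a holomorphic map. Such curves are dense in $\Mcal_h$ for the analytic topology, and every Atiyah--Kodaira surface has arbitrarily small deformations which are holomorphic images of compact ball quotient surfaces.
\end{theorem}

\begin{remark}
Our classifying maps do contract some curves, so they are not finite and $\rho$ is not injective. We do not decide whether a cocompact lattice in $\PU(2,1)$ embeds in a mapping class group, nor whether Theorem \ref{main} has an analogue in dimension at least three. The period maps of our families contract the same curves. Hence they are not totally geodesic, and they have no bearing on the Coleman--Oort conjecture, for which see \cite{mo,co}.
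\end{remark}

We now explain the idea. Call a divisor \emph{even} if all its multiplicities are even. A map from a ball quotient $Z$ lifts to a branched double covering, after a finite \'etale covering of $Z$, as soon as the branch divisor pulls back to an even divisor. So we look for maps $Z\to C\times C$ under which the diagonal becomes even.

We start from the Deligne--Mostow lattice with weights $(3,3,5,5,8)/12$. It gives a map $Z\to E\times E$, where $E=\Cbb/\Zbb[\zeta]$, under which the graphs of $1,\zeta,\zeta^2$ become even. We want to use two of the graphs to produce two pencils of higher genus, and the third to produce the diagonal. The graphs meet in three points. Over one of them the map contracts a divisor, and that divisor would occur in the diagonal with odd multiplicity. The key point is that on a suitable \'etale covering of $E\times E$ the three graphs have lifts which meet \emph{only} over a point where the map is finite. We use these lifts and discard the other components.

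Several ingredients are borrowed. The use of elliptic curves on $E\times E$ in the study of ball quotients goes back to Hirzebruch \cite{hirzebruch,bhh}. Pulling back by multiplication by $N$ on an elliptic curve, so as to obtain ramification over all $N$-torsion points, is a device of Bogomolov and Tschinkel \cite{bt}. The tower of double coverings over an elliptic curve in Section \ref{sec:families} follows Gonz\'alez-D\'iez and Harvey \cite{gh} and Zaal \cite{zaal}.

\subsection{Organization of the paper}
In Section \ref{sec:prelim} we recall the Deligne--Mostow uniformization and prove two lemmas on branched coverings. In Section \ref{sec:elliptic} we construct the map to $E\times E$ and show that the relevant divisors are even. In Section \ref{sec:domination} we deduce Theorem \ref{domination}. Finally, in Section \ref{sec:families} we prove Theorem \ref{main} and Corollary \ref{monodromy}.

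\subsection*{Notations and conventions}
We work over $\Cbb$. A \emph{compact ball quotient} is a manifold $\Gamma\bsh\Bbf^n$ with $\Gamma\subset\PU(n,1)$ a torsion-free cocompact lattice. A family of smooth curves is a smooth projective morphism with connected one-dimensional fibres. To \emph{pass to a covering} of a ball quotient $Z$ means to replace $Z$ by a connected finite \'etale covering, that is, to replace $\Gamma$ by a subgroup of finite index. We then keep the names of $Z$ and of the maps defined on it. Divisibility of pulled back divisors and finiteness of fibres are preserved under this operation.

\section{Preliminaries}\label{sec:prelim}

\subsection{Deligne--Mostow lattices}

Let $\mu=(\mu_1,\dots,\mu_5)$ be rational numbers in $(0,1)$ with sum $2$, and assume that no partial sum equals $1$. A point $(z_1,\dots,z_5)\in(\Pbb^1)^5$ is \emph{stable} if $\sum_{z_i=z}\mu_i<1$ for all $z\in\Pbb^1$. The quotient $Q_\mu$ of the set of stable points by $\mathrm{PGL}_2(\Cbb)$ is a smooth projective surface. When $\mu_i+\mu_j<1$, we write $L_{ij}\subset Q_\mu$ for the curve $z_i=z_j$, and we put $k_{ij}=(1-\mu_i-\mu_j)^{-1}$.

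\begin{theorem}[Deligne--Mostow {\cite[\S\S9--12]{dm}}]\label{DM}
Assume that all the $k_{ij}$ are integers. Then there is a cocompact lattice $\Gamma_\mu\subset\PU(2,1)$ with $\Gamma_\mu\bsh\Bbf^2\simeq Q_\mu$. The map $\Bbf^2\to Q_\mu$ is unramified away from the curves $L_{ij}$, and its ramification index along $L_{ij}$ is $k_{ij}$.

Let $d$ be the least common denominator of the $\mu_i$. The lattice is arithmetic if, for every $r\not\equiv\pm1\pmod d$ prime to $d$, the fractional parts of the $r\mu_i$ have sum $1$ or $4$.
\end{theorem}

\subsection{Branched coverings}

The first lemma is a form of Abhyankar's lemma.

\begin{lemma}[Lifting]\label{lifting}
Let $Y'\to Y$ be a finite surjective morphism of smooth connected projective varieties. Assume that it is \'etale away from a smooth divisor $R\subset Y$, possibly empty, and that its ramification indices divide $n$. Let $Z$ be a smooth connected projective variety, and let $\phi:Z\to Y$ be a surjective morphism such that all multiplicities of $\phi^*R$ are divisible by $n$. Then $\phi$ lifts to a surjective morphism $Z'\to Y'$, for some connected finite \'etale covering $Z'\to Z$.
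\end{lemma}

\begin{proof}
We show that the normalization of $Z\times_YY'$ is \'etale over $Z$. This is clear away from $\phi^{-1}(R)$. Let $z\in\phi^{-1}(R)$, and let $r$ be a local equation of $R$ at $\phi(z)$. Since $R$ is smooth, over a small polydisc around $\phi(z)$ the covering $Y'$ is a disjoint union of coverings $w^e=r$ with $e\mid n$. By assumption $\phi^*r=t^n$ for a holomorphic function $t$ near $z$. Hence the pull-back of $w^e=r$ is the union of the $e$ sections $w=\epsilon t^{n/e}$ with $\epsilon^e=1$, and its normalization is their disjoint union.

Take for $Z'$ a connected component of the normalization. Its image in $Y'$ is closed and surjects onto $Y$, so it equals $Y'$.
\end{proof}

The second lemma is the usual step in Kodaira's construction.

\begin{lemma}[Double coverings in families]\label{double}
Let $X\to T$ be a family of smooth curves of genus $h\geq1$ over a smooth connected projective variety, with $2k\geq2$ pairwise disjoint sections. Then there are a connected finite \'etale covering $T'\to T$ and a double covering $X'\to X\times_TT'$ branched exactly along the sections. The morphism $X'\to T'$ is a family of smooth curves of genus $2h-1+k$.
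\end{lemma}

\begin{proof}
Since the number of marked points is even, each fibre $X_t$ has a finite non-empty set of isomorphism classes of double coverings $X'_t\to X_t$ branched exactly at these points. They have genus $2h-1+k$. Over a small ball in $T$ the marked family is differentiably trivial, so each such covering extends over the ball, uniquely up to isomorphism.

Consider the triples formed by a point $t$, a covering $X'_t\to X_t$, and a basis of $H_1(X'_t,\Zbb/3)$. Their isomorphism classes form a finite unramified covering of $T$, and we let $T'$ be a connected component of it. The deck involution has a $(-1)$-eigenspace of dimension $2(h-1+k)>0$ on $H_1(X'_t,\Zbb/3)$. Thus a triple has no non-trivial automorphism, and the local double coverings glue over $T'$. The resulting manifolds are finite over projective varieties, hence projective.
\end{proof}

\section{Ball quotients over a product of elliptic curves}\label{sec:elliptic}

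\subsection{The lattice}\label{sec:lattice}

From now on we fix
$$\mu=\tfrac1{12}(3,3,5,5,8),\qquad Q=Q_\mu.$$
No partial sum equals $1$. The pairs of total weight greater than $1$ are $\{3,5\}$ and $\{4,5\}$. For the other pairs we have
$$k_{12}=2,\qquad k_{13}=k_{14}=k_{23}=k_{24}=3,\qquad k_{15}=k_{25}=12,\qquad k_{34}=6.$$
The fractional parts of $5\mu$ and of $7\mu$ are $\frac1{12}(3,3,1,1,4)$ and $\frac1{12}(9,9,11,11,8)$, with sums $1$ and $4$. So $\Gamma_\mu$ is a cocompact arithmetic lattice, by Theorem \ref{DM}.

\begin{lemma}[The surface $Q$]\label{blowup}
The normalization $(z_1,\dots,z_5)=(x,y,0,1,\infty)$ defines a morphism $(x,y):Q\to\Pbb^1\times\Pbb^1$, which is the blow-up of $(\infty,\infty)$ with exceptional curve $L_{34}$. If $\Delta\subset\Pbb^1\times\Pbb^1$ is the diagonal, then
$$x^*(0)=L_{13},\quad x^*(1)=L_{14},\quad x^*(\infty)=L_{15}+L_{34},\quad (x,y)^*\Delta=L_{12}+L_{34}.$$
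The first three formulas also hold for $y$, with $L_{2j}$ in place of $L_{1j}$.
\end{lemma}

\begin{proof}
In a stable configuration $z_5$ differs from $z_3$ and $z_4$. If $z_3\neq z_4$, we normalize as in the statement, and the stable configurations are exactly those with $(x,y)\neq(\infty,\infty)$.

Near $L_{34}$ the points $z_1,z_2,z_5$ differ from $z_3$ and are not all equal. We may therefore write the configuration as $(u,v,\infty,1/\epsilon,0)$ with $(u,v)\neq(0,0)$, modulo $(u,v,\epsilon)\sim(tu,tv,\epsilon/t)$. The curve $L_{34}$ is given by $\epsilon=0$, and $1/x=\epsilon u$, $1/y=\epsilon v$. These are the equations of the blow-up, and the formulas follow.
\end{proof}

Choose a torsion-free subgroup $\Gamma\subset\Gamma_\mu$ of finite index, and put $Z=\Gamma\bsh\Bbf^2$. The morphism $Z\to Q$ is finite, with ramification index $k_{ij}$ along every prime divisor over $L_{ij}$. This remains true when we pass to a covering of $Z$. We call the prime divisors of $Z$ over $L_{34}$ \emph{exceptional}. There are finitely many of them.

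\subsection{Three even elliptic curves}

Multiplication by $\zeta$ on $E=\Cbb/\Zbb[\zeta]$ has three fixed points $0,c,-c$. Let $\pi:E\to E/\langle\zeta\rangle\simeq\Pbb^1$ be the quotient map, with the coordinate chosen so that
$$\pi(0)=0,\qquad\pi(-c)=1,\qquad\pi(c)=\infty.$$
For $j=0,1,2$, let $G_j=\{(e,\zeta^je):e\in E\}\subset E\times E$.

\begin{proposition}[Evenness of the graphs]\label{graphs}
After passing to a covering of $Z$, the map $(x,y)$ lifts to a surjective morphism $(a,b):Z\to E\times E$ with the following properties.
\begin{enumerate}
\item Its fibre over $(c,c)$ is the union of the exceptional divisors, and all its other fibres are finite.
\item The divisor $(a,b)^*G_j$ is even for $j=0,1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{blowup}, the fibres of $x:Z\to\Pbb^1$ and of $y:Z\to\Pbb^1$ over $0,1,\infty$ have multiplicities $3$, $6$ or $12$. Applying Lemma \ref{lifting} twice to $\pi$, with $n=3$, we obtain $a,b:Z\to E$ with $\pi a=x$ and $\pi b=y$. The morphisms $Z\to Q$ and $\pi\times\pi$ are finite, and $(c,c)$ is the only point over $(\infty,\infty)$. Hence Lemma \ref{blowup} gives (1) and the surjectivity.

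For (2), note that $(\pi\times\pi)^*\Delta=G_0+G_1+G_2$. Let $F$ be a prime divisor of $Z$, and let $m_j$ be its multiplicity in $(a,b)^*G_j$. By Lemma \ref{blowup},
$$m_0+m_1+m_2=\begin{cases}2&\text{if $F$ lies over $L_{12}$,}\\ 6&\text{if $F$ lies over $L_{34}$,}\\ 0&\text{otherwise.}\end{cases}$$
In the first case the image of $F$ in $E\times E$ is a curve. It lies in only one of the $G_j$, so each $m_j$ is $0$ or $2$.

In the second case $F$ maps to $(c,c)$. The functions $1/x$ and $1/y$ vanish to order $6$ along $F$, and $\pi$ has ramification index $3$ at $c$. So if $s$ is a local coordinate centred at $c$, both $s\circ a$ and $s\circ b$ vanish to order $2$ along $F$. It follows that every function vanishing at $(c,c)$ pulls back to a function vanishing to order at least $2$ along $F$. All three curves $G_j$ pass through $(c,c)$. Thus $m_j\geq2$ for each $j$, and since the sum is $6$ we get $m_0=m_1=m_2=2$.
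\end{proof}

\subsection{Separation of the triple points}

The curves $G_j$ meet at $(0,0)$, $(c,c)$ and $(-c,-c)$. We now choose lifts of them which meet only over $(0,0)$.

\begin{proposition}[Separation]\label{separation}
Let $N\geq1$. After passing to a covering of $Z$, there is a surjective morphism $(p,q):Z\to E\times E$ with the following properties.
\begin{enumerate}
\item For every $\tau\in E[N]$, the divisors $p^*(\tau)$, $q^*(\tau)$ and $(q-p)^*(\tau)$ are even.
\item The fibres of $(p,q)$ over $E[N]\times E[N]$ are finite.
\item The curves contracted by $(p,q)$ are exactly the exceptional divisors.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the endomorphism
$$\psi:E\times E\to E\times E,\qquad\psi(u,v)=N\cdot(u+\zeta v,\ u+\zeta^2v).$$
Its determinant $N^2(\zeta^2-\zeta)$ is non-zero, so it is finite \'etale. After passing to a covering, we can write $(a,b)=\psi\circ(p,q)$ with $(p,q)$ surjective. Then (3) follows from Proposition \ref{graphs}(1). So does (2), because $\psi$ maps $E[N]\times E[N]$ to $(0,0)\neq(c,c)$.

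Since $1+\zeta+\zeta^2=0$, we have
$$\psi(u,0)=N(u,u),\qquad\psi(0,v)=N(\zeta v,\zeta^2v),\qquad\psi(u,u)=-N(\zeta^2u,\zeta u).$$
These points lie in $G_0$, $G_1$ and $G_2$ respectively. As $\psi$ kills $E[N]\times E[N]$, for $\tau\in E[N]$ it maps the curves
$$\{v=\tau\},\qquad\{u=\tau\},\qquad\{v-u=\tau\}$$
into $G_0$, $G_1$ and $G_2$ respectively. The divisors $\psi^*G_j$ are smooth and reduced, so each of these curves is a connected component of one of them. Its pull-back to $Z$ is therefore a union of connected components of $(a,b)^*G_j$, taken with their multiplicities. It is even by Proposition \ref{graphs}(2), which proves (1).
\end{proof}

\subsection{Passage to curves of higher genus}

\begin{definition}[Admissible coverings]
A non-constant morphism $B\to E$ from a smooth connected projective curve is \emph{$N$-admissible} if it is unramified away from $E[N]$ and its ramification indices are at most $2$.
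\end{definition}

\begin{proposition}[Even sections]\label{sections}
Let $(p,q)$ be as in Proposition \ref{separation}. Let $\beta:B\to E$ and $\delta:D\to E$ be $N$-admissible, and let $\sigma\in E[N]$.
\begin{enumerate}
\item After passing to a covering of $Z$, there are morphisms $\tilde p:Z\to B$ and $\tilde q:Z\to D$ with $\beta\tilde p=p$ and $\delta\tilde q=q+\sigma$.
\item For any such lifts, $(\tilde p,\tilde q):Z\to B\times D$ is surjective. If $s:B\to D$ satisfies $\delta s=\beta+\tau$ for some $\tau\in E[N]$, then the graph $G_s$ of $s$ pulls back to an even divisor on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Proposition \ref{separation}(1) and Lemma \ref{lifting}, with $R=E[N]$ and $n=2$. The map $(\tilde p,\tilde q)$ is surjective because $(p,q+\sigma)$ is.

Let $F$ be a prime divisor in the support of $(\tilde p,\tilde q)^*G_s$. On $F$ we have $q-p=\tau-\sigma\in E[N]$. So for $z\in F$, the point $p(z)$ lies in $E[N]$ if and only if $q(z)$ does. By Proposition \ref{separation}(2), this happens for only finitely many $z$.

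Take a point $z\in F$ outside this finite set. Then $\beta\times\delta$ is \'etale at $(\tilde p(z),\tilde q(z))$. Near this point, the pull-back of the curve $\{v-u=\tau\}\subset E\times E$ is smooth and reduced. It contains $G_s$, so the two divisors agree there. Hence $F$ has the same multiplicity in $(\tilde p,\tilde q)^*G_s$ as in $(q-p)^*(\tau-\sigma)$. This multiplicity is even by Proposition \ref{separation}(1).
\end{proof}

\section{Domination of Atiyah--Kodaira surfaces}\label{sec:domination}

In this section we apply Proposition \ref{sections} to the diagonal of $C\times C$.

\begin{proof}[Proof of Theorem \ref{domination}]
Let $\alpha$ be the given $1$-form on $C$. After multiplying it by a positive integer, we may assume that its absolute periods lie in $\Zbb[\zeta]$. Integration of $\alpha$ from one of its zeros defines a morphism $C\to E$. This morphism is ramified exactly at the zeros of $\alpha$, with index $2$. Its branch points are torsion points, because the relative periods lie in $\Qbb(\zeta)$. So it is $N$-admissible for some $N$.

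Apply Proposition \ref{sections} with $B=D=C$, $\sigma=\tau=0$ and $s=\mathrm{id}$. We obtain a surjection $Z\to C\times C$ under which the diagonal pulls back to an even divisor. By Lemma \ref{lifting}, every Atiyah--Kodaira surface over $C$ is then the image of a finite \'etale covering of $Z$.

Now consider the moduli space of pairs $(C,\alpha)$, where $C$ has genus $h$ and $\alpha$ has simple zeros. The relative periods are local orbifold coordinates on this space (see e.g.\ \cite{zorich}), and $\Qbb(\zeta)$ is dense in $\Cbb$. So the pairs with relative periods in $\Qbb(\zeta)$ are dense. The projection to $\Mcal_h$ is continuous, and it is surjective by Bertini's theorem. This proves the density assertion.

Finally, let $S\to C\times C$ be any Atiyah--Kodaira surface, and let $\mathcal C\to V$ be a universal deformation of $C$ over a small ball. The pair formed by $\mathcal C\times_V\mathcal C$ and its diagonal is differentiably trivial over $V$. Hence the branched covering $S$ extends to a smooth proper family of Atiyah--Kodaira surfaces over $V$. By what we have shown, its members over a dense subset of $V$ are images of compact ball quotients.
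\end{proof}

\section{Families of smooth curves}\label{sec:families}

In this section we construct a family of curves of genus $4$ over $Z$ with many disjoint sections, and we take double coverings of its fibres. Fix $g\geq8$ and put $k=g-7$. Choose $N$ with $N^2\geq2k$, and let $(p,q):Z\to E\times E$ be as in Proposition \ref{separation}.

\subsection{A Kodaira surface with fibres of genus four}

Choose a non-zero point $\tau\in E[N]$ and a double covering $\delta:D\to E$ branched at $0$ and $\tau$. The curve $D$ has genus $2$, and $\delta$ is $N$-admissible. Let $B$ be a connected component of the normalization of
$$\{(d_0,d_1)\in D\times D:\delta(d_1)=\delta(d_0)+\tau\}.$$
Let $s_0,s_1:B\to D$ be the projections, and put $\beta=\delta s_0$. Then
$$\delta s_0=\beta,\qquad\delta s_1=\beta+\tau.$$
The covering $\beta$ is the compositum of two double coverings of $E$ which are branched within $E[N]$. It is thus Galois with a group of exponent $2$, and it is $N$-admissible.

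Since $\tau\neq0$, the graphs $G_{s_0}$ and $G_{s_1}$ are disjoint sections of $B\times D\to B$. Replacing $B$ by a finite \'etale covering preserves all these properties. So by Lemma \ref{double} we may assume that there is a double covering
$$S\to B\times D$$
branched along $G_{s_0}+G_{s_1}$. Then $S\to B$ is a family of smooth curves of genus $4$.

Recall the theorem of de Franchis: a smooth projective curve has only finitely many non-constant maps to a given curve of genus at least $2$. The branch point $s_0(t)$ of $S_t\to D$ varies with $t\in B$, so $S\to B$ is not isotrivial. Thus $S$ is a Kodaira surface.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a subset $\Sigma\subset E[N]$ with $2k$ elements. By Proposition \ref{sections}(1), after passing to a covering we have a lift $\tilde p:Z\to B$ of $p$, and for each $\sigma\in\Sigma$ a lift $\tilde q_\sigma:Z\to D$ of $q+\sigma$. By Proposition \ref{sections}(2), the smooth divisor $G_{s_0}+G_{s_1}$ pulls back to an even divisor under each $(\tilde p,\tilde q_\sigma)$. Hence Lemma \ref{lifting} gives, after passing to a further covering, surjective morphisms
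$$\phi_\sigma:Z\to S\qquad(\sigma\in\Sigma)$$
which lift $(\tilde p,\tilde q_\sigma)$. In particular $Z$ maps onto the Kodaira surface $S$.

All the $\phi_\sigma$ lie over $\tilde p$, so they define sections of the family $X=S\times_BZ\to Z$. The image of $\phi_\sigma(z)$ under $S\to D\to E$ is $q(z)+\sigma$. Therefore these $2k$ sections are pairwise disjoint. By Lemma \ref{double}, after passing to a last covering there is a double covering $Y\to X$ branched along them. Then $Y\to Z$ is a family of smooth curves of genus $2\cdot4-1+k=g$. The lattice of $Z$ is a torsion-free subgroup of finite index in $\Gamma_\mu$, so it is cocompact and arithmetic by \S\ref{sec:lattice}.

Let $F\subset Z$ be an irreducible curve contracted by the classifying map, so that all $Y_z$ with $z\in F$ are isomorphic. Each $Y_z$ has a map $Y_z\to X_z\to D$ of degree $4$, whose branch locus contains $s_0(\tilde p(z))$ and the points $\tilde q_\sigma(z)$. By the theorem of de Franchis, only finitely many subsets of $D$ occur as such a branch locus for $z\in F$. Hence $s_0\tilde p$ and $\tilde q_\sigma$ are constant on $F$. Composing with $\delta$, we see that $p$ and $q$ are constant on $F$. By Proposition \ref{separation}(3), $F$ is one of the finitely many exceptional divisors.
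\end{proof}

\begin{remark}
Conversely, the maps $\tilde p$ and $\phi_\sigma$ are constant on an exceptional divisor, because $B\to E$ and $S\to E\times E$ are finite. So the classifying map contracts every exceptional divisor, and the monodromy along such a divisor is finite. The fundamental group of the divisor has infinite image in $\Gamma$, since $\Bbf^2$ contains no compact curve. This is why $\rho$ is not injective.
\end{remark}

\subsection{The monodromy}

A subgroup of $\Mod_g$ is \emph{irreducible} if it preserves no non-empty system of disjoint essential simple closed curves up to isotopy. We use the following known facts.
\begin{enumerate}
\item[(M1)] The monodromy group of a non-isotrivial family of smooth curves over a projective curve is irreducible \cite{mcmullen}.
\item[(M2)] An infinite normal subgroup of an irreducible subgroup of $\Mod_g$ is irreducible, and it contains a pseudo-Anosov element \cite[Chapter 7]{ivanov}.
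\item[(M3)] The centralizer of a pseudo-Anosov element is virtually cyclic \cite{mccarthy,ivanov}.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{monodromy}]
After passing to a covering we may assume that $\Gamma'=\Gamma$. Put $H=\rho(\Gamma)$. Applying (M1) to the normalization of a curve in $Z$ which is not contracted, we see that $H$ is irreducible.

Let $\lambda\in H^2(\Mod_g,\Qbb)$ be the first Chern class of the Hodge bundle. It is ample on $\Mcal_g$, and $Z\to\Mcal_g$ is generically finite onto its image. So $\rho^*\lambda^2\neq0$ in $H^4(Z,\Qbb)=H^4(\Gamma,\Qbb)$. Dividing a group by a finite normal subgroup does not change its rational cohomology. We obtain:
\begin{enumerate}
\item[$(*)$] if $H_0\subset H$ is a finite normal subgroup, then $\Gamma\to H/H_0$ does not factor through any group $G$ with $H^4(G,\Qbb)=0$.
\end{enumerate}
In particular $H$ is neither finite nor virtually cyclic.

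We claim that if $K$ and $K'$ are normal subgroups of $\Gamma$ with infinite images in $H$, then $\rho(K\cap K')$ is infinite. Suppose that it is finite. By (M2), $\rho(K)$ contains a pseudo-Anosov element $f$. The commutators of $f$ with elements of $\rho(K')$ lie in $\rho(K\cap K')$, so $f$ has only finitely many conjugates under $\rho(K')$. Thus a subgroup of finite index in $\rho(K')$ centralizes $f$, and $\rho(K')$ is virtually cyclic by (M3).

The group $\rho(K')$ therefore has a characteristic infinite cyclic subgroup $\langle f'\rangle$ of finite index. The element $f'$ has a non-trivial power in common with $f$, so it is pseudo-Anosov. Since $\langle f'\rangle$ is normal in $H$, a subgroup of index at most $2$ in $H$ centralizes $f'$. By (M3), $H$ is virtually cyclic. This contradiction proves the claim.

Now suppose that $\bigcap_i\ker\chi_i\subset\ker\rho$. By the claim, $H_0=\rho(\ker\chi_i)$ is finite for some $i$. Then $\Gamma\to H/H_0$ factors through $\chi_i(\Gamma)$. This is a subgroup of a free group or of a surface group, so its fourth rational cohomology vanishes, contrary to $(*)$.
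\end{proof}

\end{document}
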